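# Shape independence of the spectrum, ground state and dynamics of trapped bosons with a hard core and a van der Waals tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare two gases of $N$ trapped bosons whose pair potentials have the same scattering length $a_s$, with $Na_s$ fixed. The potentials may have a hard core and an attractive $r^{-6}$ tail of any strength below the threshold for binding a cluster. We prove that all energy levels of order $N$ agree up to $O(N^{-1/4+\varepsilon})$, and that the $N$-body ground states agree in norm to the same accuracy. The one-body density, the pair distribution and the momentum distribution are therefore shape independent. The shape remains visible in the pair distribution at separations of order $a_s$, where we find the limiting profile. As consequences we obtain the Bogoliubov spectrum and the time-dependent Gross–Pitaevskii equation for these potentials, including hard spheres.

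## I. Introduction

The theory of dilute Bose gases rests on the shape-independent approximation, in which the interatomic potential enters only through its scattering length. Biswas, Chakrabarti and Das [1] tested it for a hard core with a van der Waals tail, using a numerical method that retains two-body correlations. Four potentials with a common $a_s$ gave the same one-body density and pair distribution, but different energies.

Rigorous work on trapped gases mostly concerns the Gross–Pitaevskii (GP) limit, $N\to\infty$ at fixed $Na_s$. For repulsive potentials, including hard cores, the leading energy and complete condensation are known [2–5]. The order-one term in the energy and the excitation spectrum are known for integrable repulsive potentials [6–8], recently without radial symmetry or compact support [9]. For soft potentials on a torus the next term in the energy is also known [10]. For hard spheres, the order-one term has been obtained as an upper bound on the torus [11].

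In the thermodynamic limit, the Lee–Huang–Yang energy is established for hard spheres [12,13], and recent preprints treat their condensation and momentum distribution [14]. These results concern homogeneous repulsive gases and do not resolve individual levels.

Less is known when the potential has an attractive part. Lieb and Yngvason [3] conjectured that the leading energy remains universal as long as no cluster binds. This was proved for sufficiently shallow or narrow wells of finite range [15,16]. The GP dynamics has been derived for soft repulsive potentials [17], and for essentially the class of Ref. [16] in Ref. [18].

Our first aim is to prove shape independence for the full many-body wave function and for each energy level, with a hard core and an attractive tail present. Our second aim is to find where it fails. To our knowledge, the resulting excitation spectrum, order-one lower bound on the energy, and GP dynamics are new even for pure hard spheres.

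Section II derives an estimate that compares two many-body Hamiltonians directly. Section III applies it to the energies, the correlation functions and the time evolution. Section IV contains the conclusions.

## II. Method of isolated clusters

In units with $\hbar^2/2m=1$, the Hamiltonian is

$$H=\sum_{i=1}^N\left(-\Delta_i+\omega^2x_i^2\right)+\sum_{i<j}N^2v(Nr_{ij}),\qquad r_{ij}=|x_i-x_j|.\tag{1}$$

It acts on symmetric functions. We take $\omega=1$, or $\omega=0$ for a released gas. A hard core means that wave functions vanish there, and $H$ is defined by its quadratic form.

We call a radial potential $v$ *admissible* if it has the following two properties.

* It equals $+\infty$ for $r<r_c$ and obeys $|v(r)|\le C(1+r)^{-6}$ for $r>r_c$. If $r_c=0$, it has finite range.
* There is $\delta>0$ such that, for every $n$ and every $\psi\in H^1(\mathbb R^{3n})$ vanishing on the cores,

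$$\int|\nabla\psi|^2+\sum_{i<j}v(r_{ij})|\psi|^2\ \ge\ \delta\int|\nabla\psi|^2+\delta\int\sum_{i<j}\mathbf 1(r_{ij}<\delta)|\psi|^2 .\tag{2}$$

For a hard core the last term vanishes once $\delta<r_c$. Condition (2) then says that no cluster binds, even if the mass is increased slightly. Hard spheres are admissible. So are bounded repulsive potentials of finite range that have a positive lower bound near the origin.

Let $f$ be the regular solution of $-2\Delta f+vf=0$, vanishing on the core. Condition (2) with $n=2$ excludes nodes and a zero-energy resonance. Hence we can normalize $f$ so that it is positive outside the core and

$$f=1-a/r+O(r^{-4}),\qquad f'=a/r^2+O(r^{-5}).$$

The scattering length of the interaction in (1) is $a_s=a/N$.

Fix two admissible potentials $v,\tilde v$ with the same $a$. A tilde marks quantities that belong to $\tilde v$. Choose $R_0\ge1+\max(r_c,\tilde r_c)$, larger also than the range of either potential that has no core. Let $g(r)$ increase linearly from $0$ at $r\le R_0$ to $1$ at $r\ge R_0+1$. Put

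$$G=\prod_{i<j}g(r_{ij}),\qquad P_E=\mathbf 1(H\le E),\qquad B_E=\tilde P_E\,G\,P_E .$$

**Proposition.** *For every $\varepsilon>0$, all large $N$ and all $N\le E\le N^{3/2}$,*

$$\|\tilde HB_E-B_EH\|\le C_\varepsilon N^{\varepsilon-5/2}E^{9/4}.\tag{3}$$

The rest of this section proves (3). We first show that three atoms are rarely close together. We then show that an isolated close pair is described accurately by $f$. For such a pair, the difference between the two Hamiltonians reduces to a Wronskian that vanishes at infinity because $a=\tilde a$.

Several tools are classical. The pair count follows Dyson [2], and the weighted estimates are of Agmon type [19]. Dividing by $f$ to gain regularity is an idea of Erdős, Schlein and Yau (see Ref. [17], Sec. 2).

In this section we multiply all lengths by $N$ and divide all energies by $N^2$. The interaction becomes $v(r_{ij})$ and the trap becomes $\omega^2N^{-4}x^2$. The energy cutoff becomes $\lambda=E/N^2\in[N^{-1},N^{-1/2}]$. We write $q$ for the quadratic form of the rescaled $H$.

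### A. Two preliminary inequalities

**Lemma 1.** *For $\varepsilon>0$, uniformly in the particle number,*

$$\int|\nabla\psi|^2+\int\sum_{i<j}(1+r_{ij})^{-3-\varepsilon}|\psi|^2\le C_\varepsilon\,q[\psi].$$

*Proof.* The gradient term is controlled by (2). Let $d_i$ be the distance from $x_i$ to its nearest neighbour, and put $\nu=3+\varepsilon/2$. For every $L>0$,

$$\int_0^L(1+r)^{-\nu}|u|^2r^2dr\le C\int_0^L\left(|u'|^2+\mathbf 1(r<\delta)|u|^2\right)r^2dr .$$

Indeed, for $r\ge\delta$ the right side bounds $|u(r)|^2$. This follows by comparing $u(r)$ with its mean over $[\delta/2,\delta]$ and using the Schwarz inequality.

Apply this inequality in the variable $x_i$, along the rays from each other particle to the boundary of its Voronoi cell. By (2), the expectation of

$$Z=\sum_i(1+d_i)^{-\nu}+\sum_{i<j}\mathbf 1(r_{ij}<\delta)$$

is then at most $Cq[\psi]$.

Consider a cube of side $2s$, $s\ge1$, containing $m\ge2$ particles. They have $d_i\le4s$, and the balls $B(x_i,d_i/2)$ are disjoint. If $m\le C_0s^3$, it follows that $\sum(1+d_i)^3\le Cs^3$, and so $m^2\le Cs^\nu\sum(1+d_i)^{-\nu}$ by the Schwarz inequality. If $m>C_0s^3$ with $C_0$ large, subdividing into cells of diameter less than $\delta$ gives at least $cm^2/s^3$ pairs closer than $\delta$.

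Averaging over translations of a grid of such cubes gives $\#\{i<j:r_{ij}\le s\}\le Cs^\nu Z$. Multiply by $s^{-3-\varepsilon}$ and sum over $s=1,2,4,\dots$. ∎

For a set $S$ of $k$ particles with centre of mass $X_S$, define the hyperradius

$$\rho_S=\Big(\sum_{i\in S}|x_i-X_S|^2\Big)^{1/2}.$$

Let $h_k=-\Delta+\sum v(r_{ij})$ be the internal Hamiltonian of $S$, in orthonormal Jacobi coordinates on $\mathbb R^{3k-3}$. By (2), $h_k\ge-\delta\Delta$.

For a pair the Jacobi vector is $z=(x_i-x_j)/\sqrt2$. We regard $f$, $g$ and $v$ as functions of $\rho=|z|$. On radial functions we have the Darboux factorization

$$h_2=Q^*Q,\qquad Q\psi=f\,\partial_\rho(\psi/f),\qquad Q^*w=-\frac{\partial_\rho(\rho^2fw)}{\rho^2f}.$$

**Lemma 2.** *Each of the following operators is bounded below by $\beta^2(\rho+R)^{-2}$, provided $0<\beta<\beta_*$ and $R$ is large enough:*

1. *$h_k$, with $\beta_*=(3k-5)/2$;*
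2. *$h_2$ restricted to angular momenta $\ge2$, with $\beta_*=5/2$;*
3. *$QQ^*$, with $\beta_*=3/2$.*

*Proof.* In cases 1 and 2, $\beta_*^2$ is the Hardy constant of the free Laplacian. Put $t=\rho+R$. Choose a partition $\sum_m\chi_m(t)^2=1$ with $\chi_m$ supported in $[M^m,M^{m+2}]$ and $\sum_m\chi_m'^2\le C(t\log M)^{-2}$. By the IMS localization formula, it suffices to prove the following for fixed $M$ and $\beta<\beta_*$ and all large $L$:

$$h_k[\psi]\ge\beta^2\int\min(L^{-2},\rho^{-2})|\psi|^2\quad\text{whenever }\operatorname{supp}\psi\subset\{\rho\le M^2L\}.$$

Suppose this fails along a sequence $L\to\infty$. Rescale by $L$ and normalize the integral on the right to one. The resulting functions $\psi_L$ are bounded in $H^1$, so a subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $\psi$.

Let $\xi\in C_c^\infty$ be supported away from the planes $x_i=x_j$. On its support the rescaled potential is $O(L^{-4})$. Positivity of the rescaled form at $\psi_L-\xi$ therefore gives

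$$\beta^2\ge2\operatorname{Re}\langle\nabla\xi,\nabla\psi\rangle-\|\nabla\xi\|^2 .$$

The planes have codimension three, so such $\xi$ are dense in $H^1$. Thus $\beta^2\ge\|\nabla\psi\|^2\ge\beta_*^2$, a contradiction.

In case 3 put $F=\rho^2fw$ and $m(\rho)=\int_0^\rho s^2f^2ds$. If $w,Q^*w\in L^2$, then $F$ has a limit at the edge of the core (at the origin if $r_c=0$). The limit is zero, because $F/(\rho f)\in L^2(d\rho)$. The one-dimensional Hardy inequality in the variable $m$ gives

$$\int|Q^*w|^2\rho^2d\rho=\int\Big|\frac{dF}{dm}\Big|^2dm\ge\frac14\int\Big(\frac{m'}m\Big)^2|w|^2\rho^2d\rho .$$

Now $m'/m\sim3/\rho$ at infinity, and $m'/m$ has a positive lower bound on bounded sets outside the core. The claim follows. ∎

### B. Crowded configurations

Fix $0<\varepsilon<1/8$ and set

$$\ell=\lambda^{-1/2}N^{-\varepsilon}.$$

We write $A\lesssim B$ for $A\le C_\varepsilon N^{c\varepsilon}B$, where $c$ is a numerical constant. Let $\chi$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be linear in between.

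Take a normalized $\psi$ in the range of $P_E$. It is convenient to work with the $\ell^2$-valued function

$$\Psi=\big(\psi,\ (H/2\lambda)\psi,\ (H/2\lambda)^2\psi,\dots\big).$$

It satisfies $\|\Psi\|^2\le4/3$ and $H\Psi=2\lambda\mathsf S\Psi$, where $\mathsf S$ is the left shift. In particular $|H\Psi|\le2\lambda|\Psi|$ pointwise. For every bounded real Lipschitz function $\phi$, the IMS formula then gives

$$q[\phi\Psi]\le\int\left(2\lambda\phi^2+|\nabla\phi|^2\right)|\Psi|^2.\tag{4}$$

We abbreviate $\mathbb P(\mathcal A)=\int_{\mathcal A}|\Psi|^2$.

For an integer $K\ge4$, let $\sigma$ be the least $s$ for which one of the following holds: some set of $K$ particles has $\rho_S\le s$, or at least $K\log^2N$ triples have $\rho_S\le s$. Each $\rho_S$ is 1-Lipschitz on $\mathbb R^{3N}$, and hence so is $\sigma$.

**Lemma 3.** *There is $K$, independent of $N$ and $\lambda$, such that $\mathbb P(\sigma\le2\sqrt K\ell)\le CN^{-4}$.*

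*Proof.* Let $\xi$ have Fourier support in $\sum_ip_i^2\le\Lambda$, and put $\mu(p)=\mathbf 1(p^2\le\Lambda)/(p^2+\Lambda/N)$. Fix the relative positions within a set $S$ of $k$ particles, and apply the Schwarz inequality to their momenta at fixed total momentum. Integrating over the relative positions gives

$$\int_{\rho_S\le2s}|\xi|^2\le(Cs^3)^{k-1}\|\mu^{*k}\|_\infty\int\prod_{i\in S}(p_i^2+\Lambda/N)\,|\hat\xi|^2 .$$

The products on the right, summed over $S$, are at most $(2\Lambda)^k/k!$. Young's inequality gives

$$\|\mu^{*3}\|_\infty\le\|\mu\|_{3/2}^3\le C\log^2N,\qquad\|\mu^{*K}\|_\infty\le\|\mu\|_{4/3}^4\|\mu\|_1^{K-4}\le C^K\Lambda^{(K-3)/2}.$$

Take $\Lambda=M/s^2$ with $M\ge1$. Then

$$\int_{\sigma\le2s}|\xi|^2\le\Big(\frac{CM^3}K+\frac{(CM^{3/2})^K}{K!}\Big)\|\xi\|^2\le\tfrac12\|\xi\|^2$$

if $K=K(M)$ is large.

Taking adjoints, a function supported in $\{\sigma\le2s\}$ has at least half of its squared norm at $\sum p_i^2>M/s^2$. Apply this to $\chi(\sigma/s)\Psi$ and use (2) and (4). We obtain

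$$\tfrac12\delta M\,\mathbb P(\sigma\le s)\le3\,\mathbb P(\sigma\le2s)\qquad(s\le\lambda^{-1/2}).$$

Starting from $s=2\sqrt K\ell$, this can be iterated at least $\varepsilon\log_2N-C_K$ times. Choose $M$ with $\delta M/6\ge2^{4/\varepsilon}$. ∎

### C. Three-body encounters

With $K$ fixed, we choose $R\ge R_0+1$ large and then $\eta\le1/8$ small. Both are independent of $N$ and $\lambda$, and all constants are chosen to serve both potentials. For $2\le|S|\le K$ define

$$t_S=\rho_S+R,\qquad D_S=\min\Big(\ell,\ \min_{j\notin S}|x_j-X_S|\Big),$$

$$I_S=\{t_S\le\eta D_S\},\qquad J_S=\{\eta D_S<t_S<2\eta D_S\},\qquad \hat I_S=I_S\cup J_S .$$

We call $S$ *isolated* on $\hat I_S$, and we omit the index $S$ when it is clear.

On the larger set $\{t<3\eta D\}$, each member of $S$ is at distance at least $D/2\ge R_0+1$ from every outside particle. The total interaction of $S$ with the outside is then at most $CD^{-3}$ in absolute value. This follows from packing if $r_c>0$. If $r_c=0$ the interaction is zero.

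Two different isolated sets $S,S'$ of equal size are disjoint. Otherwise take $i\in S\cap S'$ and $j\in S'\setminus S$. Then $2\rho_{S'}\ge r_{ij}\ge D_S/2>2\rho_S$, and by symmetry also $\rho_S>\rho_{S'}$.

We use the weights

$$\phi=t^{-\beta}D^{\gamma/2}\chi\big(t/(\eta D)\big)\tag{5}$$

for finitely many pairs $(\beta,\gamma)$. The gradients of $t$ and $D$ are orthogonal, $|\nabla D|^2\le2$, and $\lambda\le D^{-2}$. Therefore

$$(2\lambda+CD^{-3})\phi^2+|\nabla\phi|^2\le\begin{cases}(\beta^2+C'\eta^2)\,t^{-2\beta-2}D^\gamma&\text{on }I,\\ C_\eta\,t^{-2\beta-2}D^\gamma&\text{on }J.\end{cases}\tag{6}$$

In $q[\phi\Psi]$ we may drop the trap, the kinetic energy of $X_S$, and the energy of the outside particles. The last is nonnegative by (2). For $\beta<\beta'<(3|S|-5)/2$, Lemma 2 then gives

$$q[\phi\Psi]\ge\int(\beta'^2t^{-2}-CD^{-3})\phi^2|\Psi|^2 .$$

Combining this with (4) and (6), for small $\eta$, yields

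$$\int_{\hat I_S}t^{-2\beta-2}D^\gamma|\Psi|^2\le C\int_{J_S}t^{-2\beta-2}D^\gamma|\Psi|^2 .\tag{7}$$

Now define the size of the smallest triple and an energy density by

$$\tau=\min\Big(\ell,\min_{|S|=3}t_S\Big),\qquad e=|\nabla\Psi|^2+\sum_{|S|=2}t_S^{-3-\varepsilon}|\Psi|^2 .$$

Adding a particle at distance $d$ from $X_S$ increases $\rho_S^2$ by at most $d^2$. Hence

$$\tau\le t_S+D_S\quad\text{for every pair }S.\tag{8}$$

**Lemma 4.** *For $0\le m\le4$ we have $\int\tau^{-m}e\lesssim\lambda^{1+m/2}$.*

*Proof.* Let $\mathcal G=\{\sigma>2\sqrt K\ell\}$ and $p=6-\varepsilon$, and put

$$m_k=\sum_{|S|=k}\int_{\mathcal G\cap\{t_S\le\ell\}}t_S^{-p}|\Psi|^2 .$$

Then $m_K=0$. For $3\le k<K$, a configuration in $\mathcal G$ has at most $C\log^2N$ sets of size $k$ with $\rho_S\le\ell$. Indeed, each contains a triple with hyperradius at most $\ell$, and a ball of radius $2\ell$ contains fewer than $K$ particles.

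Use (7) with $2\beta+2=p$ and $\gamma=0$ to move the contribution of $I_S$ to $J_S$. At most $N$ sets of size $k$ are isolated at once. By Lemma 3, the part of $J_S$ outside $\mathcal G$ therefore contributes at most $CN^{-3}$ in total.

What remains lies in $\mathcal G\cap\{\eta D_S<t_S\le\ell\}$. The region $t_S\ge\eta\ell/2$ contributes at most $C\ell^{-p}\log^2N$. In the other region $D_S<\ell/2$. Adding the nearest outside particle then gives a set $S'$ with $t_{S'}\le(1+1/\eta)t_S\le\ell$. Each $S'$ arises at most $k+1$ times. Thus

$$m_k\le Cm_{k+1}+C\ell^{-p}\log^2N+CN^{-3}.$$

Downward induction gives $m_3\lesssim\lambda^3$. With Lemma 3, this shows $\mathbb P(\tau\le s)\lesssim\lambda^3s^6$ for $1\le s<\ell$. The same bound is trivial for $s\ge\ell$.

Insert $\phi=\chi(\tau/s)$ in (4) and apply Lemma 1. This gives

$$\int_{\tau\le s}e\le Cs^{-2}\,\mathbb P(\tau\le2s)\lesssim\lambda^3s^4\qquad(1\le s\le2\ell).$$

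A dyadic sum proves the case $m=4$. The other cases follow from $\tau\le\lambda^{-1/2}$. ∎

### D. Isolated pairs

**Lemma 5.** *With sums over all pairs $S$, and with $r$ the separation of the pair,*

$$\sum_S\int_{\hat I_S}t^{-3+\varepsilon}D^{-1}|\Psi|^2\lesssim\lambda^{3/2},\tag{9}$$

$$\sum_S\int_{\hat I_S\cap\{r>R_0\}}t^{-5+\varepsilon}D\,\big|\partial_\rho(\Psi/f)\big|^2\lesssim\lambda^3 .\tag{10}$$

*Proof.* By (8), $\tau\le2D$ on $\hat I_S$. Since also $t^{2\varepsilon}\le N^\varepsilon$ there, (9) follows from Lemma 4 with $m=1$. The case $m=4$ gives in the same way

$$\sum_SY_S\lesssim\lambda^3,\qquad Y_S=\int_{\hat I_S}t^{-3+\varepsilon}D^{-5}|\Psi|^2 .\tag{11}$$

Fix a pair. Let $y$ denote its centre of mass together with the other positions. For fixed $y$, the set $\hat I$ is a ball in $z$, or is empty. On $\{t<3\eta D\}$ we have

$$H=h_2+A+W,\qquad|W|\le CD^{-3}.$$

Here $A\ge0$ is the Schrödinger operator in $y$ for the centre of mass and the other $N-2$ particles. The term $W$ consists of the interaction of the pair with the outside and the trap term $\omega^2N^{-4}\rho^2$.

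Write $\Psi=\Psi_0+\Psi_\perp$, where $\Psi_0$ is the average over directions of $z$. By Bose symmetry $\Psi$ is even in $z$, so $\Psi_\perp$ contains only angular momenta $\ge2$.

*Higher partial waves.* Take (5) with $2\beta=5-\varepsilon$ and $\gamma=1$. Test $H\Psi=2\lambda\mathsf S\Psi$ against $\phi^2\Psi_\perp$ and use $A\ge0$. This gives

$$h_2[\phi\Psi_\perp]\le\int(2\lambda\phi^2+|\nabla\phi|^2)|\Psi_\perp|^2+\|\phi\Psi_\perp/t\|\,\|t\phi W\Psi\| ,$$

where $\|t\phi W\Psi\|^2\le CY_S$. Case 2 of Lemma 2 and (6) let us absorb the integral over $I$, which bounds $\|\phi\Psi_\perp/t\|$. Reinserting that bound and using $h_2\ge-\delta\Delta_z$, we find

$$\int_It^{-5+\varepsilon}D\left(|\nabla_z\Psi_\perp|^2+t^{-2}|\Psi_\perp|^2\right)\le C\int_JD^{-6+\varepsilon}|\Psi_\perp|^2+CY_S .\tag{12}$$

*The $s$ wave.* Put $w=Q\Psi_0$. We first check that $w$ is regular enough to be used in a test function. Let $\zeta$ be smooth with bounded derivatives, equal to one near $\hat I$, and supported in $\{t<3\eta D\}$. Then $(h_2+A)\zeta\Psi\in L^2$. Since $h_2$ and $A$ are nonnegative and commute, both $h_2\zeta\Psi$ and $A^{1/2}h_2^{1/2}\zeta\Psi$ lie in $L^2$. So on $\hat I$, the function $w$ agrees with an element of the form domain of $QQ^*+A$.

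Take (5) with $2\beta=3-\varepsilon$ and $\gamma=1$, and test the equation against $Q^*(\phi^2w)$. The operator $Q$ commutes with $A$ and $\mathsf S$, and $Q^*(\phi w)=\phi Q^*w-w\,\partial_\rho\phi$. The IMS formula and $A\ge0$ therefore give

$$\|Q^*(\phi w)\|^2\le\int(2\lambda\phi^2+|\nabla\phi|^2)|w|^2+\big(\|Q^*(\phi w)\|+\|w\nabla\phi\|\big)\|\phi W\Psi\| .$$

Again $\|\phi W\Psi\|^2\le CY_S$. Case 3 of Lemma 2 and (6) yield

$$\int_It^{-5+\varepsilon}D|w|^2\le C\int_JD^{-4+\varepsilon}|w|^2+CY_S .\tag{13}$$

*Summation.* By the Poincaré inequality on spheres, $|\Psi_\perp|^2$ on the right of (12) may be replaced by $D^2|\nabla_z\Psi|^2$. On each ball in $z$ centred at the origin,

$$\int|w|^2\le C\int\left(|\nabla_z\Psi|^2+t^{-4}|\Psi|^2\right).$$

This uses $|f'/f|\le Ct^{-2}$ away from the core and the one-dimensional Hardy inequality next to it.

For $r>R_0$ the function $f$ is bounded below. Thus (12) and (13) control the part of (10) in $I$, while on $J$ we simply use $t\ge\eta D$. Altogether, the term of (10) belonging to $S$ is at most

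$$C\int_{\hat I_S}D^{-4+\varepsilon}\left(|\nabla_z\Psi|^2+t^{-4}|\Psi|^2\right)+CY_S .$$

Isolated pairs are disjoint, so their terms $|\nabla_z\Psi|^2$ add up to at most $|\nabla\Psi|^2$. The sum over $S$ is therefore $\lesssim\int\tau^{-4}e+\sum_SY_S\lesssim\lambda^3$. ∎

### E. Proof of the Proposition

Take normalized $\psi$ and $\tilde\psi$ in the ranges of $P_E$ and $\tilde P_E$. Both Hamiltonians are real, so we may assume that $\psi$ and $\tilde\psi$ are real. They are the first components of $\Psi$ and $\tilde\Psi$, so Lemmas 4 and 5 apply to them.

Since $G$ vanishes near all cores, $G\psi$ and $G\tilde\psi$ lie in both form domains. Let $G_S$ be $G$ with the factor of the pair $S$ omitted. Then

$$\langle\tilde H\tilde\psi,G\psi\rangle-\langle G\tilde\psi,H\psi\rangle=\sum_S\int G_S\,b_S,\tag{14}$$

where

$$b_S=g'\,(\psi\,\partial_\rho\tilde\psi-\tilde\psi\,\partial_\rho\psi)+g\,(\tilde v-v)\,\psi\tilde\psi .$$

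We split each term using $\chi_S=\chi(t_S/(\eta D_S))$.

*Terms with $1-\chi_S$.* Here $t_S\ge\eta D_S$, so $\tau\le Ct_S$ by (8). The potential terms are bounded by a constant times

$$\sum_S\int_{t_S\ge\eta D_S}t_S^{-6}|\psi\tilde\psi|\lesssim\int\tau^{-3}(e\tilde e)^{1/2}\lesssim\lambda^{5/2}.\tag{15}$$

The terms with $g'$ are supported where $\tau\le C$. Wherever $G_Sg'\ne0$, all separations are at least $R_0$, so each particle occurs in a bounded number of these terms. Their sum is at most $C\int_{\tau\le C}(e\tilde e)^{1/2}\lesssim\lambda^3$.

*Terms with $\chi_S$.* Here $G_S$ does not depend on $z$. For $r>R_0$ write $\psi=f\Theta$ and $\tilde\psi=\tilde f\tilde\Theta$, and let $j=f\tilde f'-\tilde ff'$. The scattering equations give

$$\rho^{-2}(\rho^2j)'=(\tilde v-v)f\tilde f .$$

Because $a=\tilde a$, the Wronskian $\rho^2j$ tends to zero at infinity. Hence $|j|\le Ct^{-5}$. This is the only step that uses the equality of the scattering lengths. We now have

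$$b_S=\Theta\tilde\Theta\,\rho^{-2}(\rho^2gj)'+g'f\tilde f\,(\Theta\,\partial_\rho\tilde\Theta-\tilde\Theta\,\partial_\rho\Theta).$$

Integrate the first term by parts in $\rho$. When the derivative falls on $\chi_S$, the result is bounded by (15). The remaining terms are at most

$$C\sum_S\int_{\hat I_S\cap\{r>R_0\}}t^{-5}\left(|\psi|\,|\partial_\rho\tilde\Theta|+|\tilde\psi|\,|\partial_\rho\Theta|\right).$$

Now $t^{-5}\le(t^{-3+\varepsilon}D^{-1})^{1/2}(t^{-5+\varepsilon}D)^{1/2}$. By the Schwarz inequality, (9) and (10), the last sum is $\lesssim\lambda^{3/4}\lambda^{3/2}$.

Thus (14) is $\lesssim\lambda^{9/4}$ in absolute value. Multiplying by $N^2$ and renaming $\varepsilon$ proves (3). ∎

## III. Results

We return to the units of (1), and first determine when the van der Waals potential is admissible. Let $v=\infty$ for $r<r_c$ and $v=-C_6/r^6$ for $r>r_c$, and put $\kappa=C_6/r_c^4$. Let $\kappa_c$ be the supremum of the $\kappa$ for which the left side of (2) is nonnegative for all $n$.

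For $0\le\kappa<\kappa_c$, condition (2) holds with $\delta=\min(r_c,1-\kappa/\kappa_c)$. For $\kappa>\kappa_c$, some cluster has a compactly supported state of negative energy. Placing order $N$ disjoint copies in the trap gives a ground-state energy below $-cN^3$, so the GP description of the ground state fails. Within this family, our hypothesis is therefore sharp apart from the single value $\kappa_c$.

The admissible range is not empty: $\kappa_c\ge3/16$. To see this, set $r_c=1$ and assign each pair to a member $i$ with the smaller nearest-neighbour distance $d_i$. The balls of radius $d_i/2$ around $x_i$ and its assigned partners are disjoint. Since $|x|^{-6}$ is subharmonic,

$$\sum_{i<j}r_{ij}^{-6}\le\sum_i\frac6{\pi d_i^3}\int_{|x|>d_i/2}\frac{dx}{|x|^6}=64\sum_id_i^{-6}.$$

Along a Voronoi ray, $|u(r)|^2\le(1-1/r)\int|u'|^2r^2dr$. Since $\int_1^\infty r^{-4}(1-1/r)dr=1/12$, we get $\sum r_{ij}^{-6}\le\frac{16}3\sum(-\Delta_i)$, as claimed.

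We also need to perturb an admissible $v$. If $b$ is bounded, radial and compactly supported, Lemma 1 shows that $v+sb$ is admissible for small $|s|$. The Wronskian identity $8\pi(a(s)-a)=s\int bff_s$, where $f_s$ is the perturbed scattering solution, gives

$$a'(0)=\frac1{8\pi}\int bf^2 .\tag{16}$$

Seiringer [20] proved that $a\ge0$ if no cluster binds. His statement is for integrable $v$. The proof also covers hard cores, because his trial state contains a factor depending on $\min r_{ij}$ that can be taken to vanish on the core. Applying this to $v+sb$ and using (16), we see that every admissible potential has $a>0$.

We may therefore choose a *reference potential* with the same $a$ that is smooth, nonnegative, compactly supported and positive at the origin. Below, $v$ and $\tilde v$ are admissible with equal $a$, and $N$ is large. We take $\omega=1$ until subsection D.

### A. Energy levels

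Let $E_0\le E_1\le\dots$ be the eigenvalues of $H$, counted with multiplicity.

**Theorem 1.** *For all $\Lambda,\varepsilon>0$ there is $C$ such that*

$$|E_k-\tilde E_k|\le CN^{-1/4+\varepsilon}\quad\text{for every }k\text{ with }E_k\le\Lambda N .$$

*Proof.* In the units of Section II, both $1-G$ and $|\nabla G|^2$ are bounded by a constant times the number of pairs closer than $R_0+1$. Lemma 1 therefore gives, in the present units,

$$\|(1-G)\xi\|^2\le CN^{-2}\langle\xi,H\xi\rangle,\qquad\langle G\xi,\tilde HG\xi\rangle\le C\langle\xi,H\xi\rangle .\tag{17}$$

For a normalized $\xi$ of energy at most $\Lambda N$, it follows that

$$\|B_{MN}\xi-\xi\|\le C(\Lambda/M)^{1/2}+C(\Lambda/N)^{1/2}.\tag{18}$$

Fix $M$ so large that this is at most $1/2$. Write $B=B_{MN}$, and let $\epsilon_N=CN^{-1/4+\varepsilon}$ be the bound (3) at $E=MN$. Put

$$X=\mathbf 1(\tilde H>E_k+4\epsilon_N)\,B\,\mathbf 1(H\le E_k).$$

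As in the Davis–Kahan theorem [21], the separation of the two spectral regions bounds $X$. Explicitly,

$$X=\int_0^\infty e^{-s(\tilde H-E_k)}(\tilde HX-XH)\,e^{s(H-E_k)}ds,$$

so $\|X\|\le1/4$. By (18), $\mathbf 1(\tilde H\le E_k+4\epsilon_N)B$ is then injective on the range of $\mathbf 1(H\le E_k)$. Hence $\tilde E_k\le E_k+4\epsilon_N$. Exchanging the two potentials, with $\Lambda+1$ in place of $\Lambda$, gives the reverse bound. ∎

Let $\varphi>0$ be the normalized minimizer of $\int|\nabla\varphi|^2+x^2|\varphi|^2+4\pi a|\varphi|^4$. Denote the minimum by $e_{\rm GP}(a)$, and put

$$h_{\rm GP}=-\Delta+x^2+8\pi a\varphi^2-e_{\rm GP}-4\pi a\|\varphi\|_4^4 .$$

Let $\Omega_1\le\Omega_2\le\dots$ be the positive eigenvalues of $\big(h_{\rm GP}^{1/2}(h_{\rm GP}+16\pi a\varphi^2)h_{\rm GP}^{1/2}\big)^{1/2}$.

Brennecke, Schlein and Schraven ([7], Theorem 1.1) treat nonnegative, radial, compactly supported $v\in L^3$, in a class of traps that includes the harmonic one. They prove that

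$$E_0=Ne_{\rm GP}(a)-4\pi a\|\varphi\|_4^4+E_{\rm Bog}+o(1),\tag{19}$$

where $E_{\rm Bog}$ is an explicit constant depending only on $a$ and the trap. They also prove that the low excitation energies are

$$\sum_in_i\Omega_i+o(1),\qquad n_i\in\{0,1,2,\dots\}.\tag{20}$$

These results apply to the reference potential, and Theorem 1 transfers them.

**Corollary.** *Equations (19) and (20) hold for every admissible potential. In particular, they hold for hard spheres and for the van der Waals potential with $\kappa<\kappa_c$.*

This does not contradict the shape-dependent energies of Ref. [1]. For a purely attractive tail without a two-body bound state, $rf$ is concave outside the core, which forces $a\le r_c$. The values quoted there, $a_s=4.33\times10^{-3}$ with a core radius of order $10^{-3}$ in oscillator units, have the opposite ordering. Those potentials bind molecules, so that calculation describes a metastable branch. Our theorems do not cover such branches.

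### B. One-body density and momentum distribution

By (20), the ground state $\psi_0$ is nondegenerate for large $N$. We take it normalized and nonnegative.

**Theorem 2.** *For every $\varepsilon>0$, $\ \|\psi_0-\tilde\psi_0\|\le C_\varepsilon N^{-1/4+\varepsilon}$.*

*Proof.* Choose $\Lambda\ge1$ with $E_0,\tilde E_0\le\Lambda N$. Decompose $G\psi_0$ according to the spectrum of $\tilde H$. Note that (3) bounds $\|(\tilde H-E_0)\tilde P_EG\psi_0\|$.

* The excited levels up to $2\Lambda N$ lie at least $\Omega_1/2$ above $E_0$. Their component has norm at most $CN^{-1/4+\varepsilon}$.
* A dyadic band $(E/2,E]$ with $4\Lambda N\le E\le N^{3/2}$ contributes at most $CN^{\varepsilon-5/2}E^{5/4}$. These bands add up to at most $CN^{\varepsilon-5/8}$.
* The component above $N^{3/2}/2$ has norm at most $CN^{-1/4}$, by (17).

Also $\|G\psi_0-\psi_0\|\le CN^{-1/2}$ by (17). So $\psi_0$ lies within $CN^{-1/4+\varepsilon}$ of a multiple of $\tilde\psi_0$. Both are normalized and nonnegative, and the claim follows. ∎

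The probability distributions of any observable in the two ground states therefore differ by at most $CN^{-1/4+\varepsilon}$ in total variation. This covers the one-body density, measured either from the trap centre or from the centre of mass. It also covers the momentum distribution, the number of atoms outside the condensate, and the joint distribution of all $N$ positions.

Complete condensation in $\varphi$ is known for the reference potential [5]. By Theorem 2 it holds for every admissible potential.

### C. Pair distribution function

Let $R_2$ be the probability density of $x_1-x_2$ in the ground state. Theorem 2 gives

$$\|R_2-\tilde R_2\|_{L^1}\le CN^{-1/4+\varepsilon}.$$

Separations of order $a_s$ have too little weight to be seen in this norm. At those separations the shape does matter, in the form long expected on physical grounds [22].

**Theorem 3.** *For every bounded, radial, compactly supported $b$,*

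$$\lim_{N\to\infty}\int b(x)\,R_2(x/N)\,dx=\|\varphi\|_4^4\int b(x)f(x)^2dx .$$

*Proof.* Let $E_0(s)$ be the ground-state energy for the potential $v+sb$. For small $|s|$ this potential is admissible, so (19) gives $E_0(s)/N\to e_{\rm GP}(a(s))$. Using $\psi_0$ as a trial state,

$$E_0(s)\le E_0+s\,\frac{N-1}2\int b(x)R_2(x/N)\,dx .$$

Divide by $Ns$ and let $N\to\infty$. Then let $s\to0$ from each side. The result follows from (16) and $e_{\rm GP}'(a)=4\pi\|\varphi\|_4^4$. ∎

Since $f$ determines $v$, any two different admissible potentials have different short-distance profiles.

### D. Time evolution

**Theorem 4.** *Let $\omega\in\{0,1\}$. Let $\xi_N$ and $\tilde\xi_N$ be normalized states whose energies, for $H$ and $\tilde H$ respectively, are at most $\Lambda N$. If $\|\xi_N-\tilde\xi_N\|\to0$, then for every $\varepsilon>0$*

$$\sup_{|T|\le N^{1/4-\varepsilon}}\big\|e^{-iTH}\xi_N-e^{-iT\tilde H}\tilde\xi_N\big\|\to0 .$$

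*Proof.* Let $B=B_{MN}$. Duhamel's formula and (3) give

$$\|e^{-iT\tilde H}B-Be^{-iTH}\|\le C_M|T|N^{-1/4+\varepsilon/2}.$$

Apply (18) to $\xi_N$ and to $e^{-iTH}\xi_N$, which has the same energy. Let $N\to\infty$ and then $M\to\infty$. ∎

Now take $\omega=0$. Suppose the initial state has energy $O(N)$ and its one-body density matrix converges in trace norm to $|u_0\rangle\langle u_0|$, with $u_0\in H^1$. For the reference potential, Erdős, Schlein and Yau ([17], Theorem 3.1) prove that the one-body density matrix at each fixed time $T$ converges to $|u_T\rangle\langle u_T|$, where

$$i\partial_Tu_T=-\Delta u_T+8\pi a|u_T|^2u_T .$$

By (17), Theorem 4 applies with $\tilde\xi_N=G\xi_N/\|G\xi_N\|$. The same conclusion therefore holds for every admissible potential. In particular, it describes the expansion of the trapped ground state after release.

## IV. Conclusion

In the GP limit, the scattering length determines the $N$-body ground state in norm and every energy level of order $N$, up to errors $O(N^{-1/4+\varepsilon})$. It also determines the many-body evolution for times up to $N^{1/4-\varepsilon}$. These statements allow a hard core and a van der Waals tail of any strength below the cluster-binding threshold. They turn the numerical observation of Ref. [1] into a theorem for all such potentials, and extend it from two distribution functions to the whole state and the spectrum.

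Shape independence fails for the pair distribution at separations of order $a_s$, and for the true ground state beyond the binding threshold. We have not determined $\kappa_c$ beyond the bound $3/16$, and we do not claim that the exponent $1/4$ is optimal. Metastable condensates, including those with $a_s<0$, are outside the scope of the method.
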